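\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\K{{\mathbb K}}
\renewcommand\P{{\mathbf P}}
\newcommand\E{{\mathbf E}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\eps{\varepsilon}
\newcommand\ii{\sqrt{-1}}
\newcommand\cR{{\mathcal R}}
\newcommand\cE{{\mathcal E}}
\newcommand\cD{{\mathcal D}}
\newcommand\m{{\mathfrak m}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp local universality of zeroes of random polynomials}
\author{Claude}
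\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f=\sum_{i=0}^n c_i\xi_iz^i$ be a flat, elliptic or Kac polynomial, where the $\xi_i$ are independent copies of a variable $\xi$ of mean zero and variance one. Tao and Vu showed that, if $\xi$ has a finite moment of order greater than two, then the local correlation functions of the zeroes agree with the gaussian ones up to $O(n^{-c})$ for a small $c>0$. We remove the moment hypothesis, extend the result to the whole plane, and find the rate. At a point where about $L$ terms of $f$ have nearly maximal size, the error is
$O(\E\min(|\xi|^2,|\xi|^4/L))$,
for real, complex and mixed correlations of every order, and even for indicator test functions. The resulting exponent is optimal in every moment class. The only exceptions are Kac polynomials near finitely many roots of unity, where we obtain an additional term that is optimal up to a factor $n^\eps$.

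As applications, a Kac polynomial has $\frac2\pi\log n+O(1)$ real zeroes on average whenever $\xi$ is real, and under a fourth moment assumption we find the $\log n$ term in the expected number of real zeroes of flat and elliptic polynomials.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Models of random polynomials}

We work in the following setting.

\begin{definition}[Random polynomials]
Let $\xi$ be a real or complex random variable with $\E\xi=0$ and $\E|\xi|^2=1$, called the \emph{atom distribution}, and let $\xi_0,\dots,\xi_n$ be independent copies of it. Put
$$f_\xi(z):=\sum_{i=0}^n c_i\xi_iz^i .$$
The polynomial is \emph{flat} (or Weyl) if $c_i=1/\sqrt{i!}$, \emph{elliptic} if $c_i=\binom ni^{1/2}$, and \emph{Kac} if $c_i=1$.
\end{definition}

Throughout, $g$ is the centered gaussian whose real and imaginary parts have the same covariance matrix as those of $\xi$. We write $N_B(f)$ for the number of zeroes of $f$ in $B$, with multiplicity, and set $N_B(0)=0$.

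The relevant large parameter is not the degree, but the number of terms $c_iz^i$ of nearly maximal size. Where it is large, this number is comparable to the \emph{effective length}
$$L(z):=\begin{cases}
\min\Big(|z|,\ \dfrac{\sqrt n}{1+\max(|z|-\sqrt n,0)}\Big)&\text{(flat)},\\[2mm]
\sqrt n\,|z|/(1+|z|^2)&\text{(elliptic)},\\[1mm]
\min\big(n,\ 1/\big|\log|z|\big|\big)&\text{(Kac)}.
\end{cases}$$
The microscopic scale at $z$ is $\ell(z):=|z|/L(z)$. The region $L(z)<1$ contains only $O(1)$ zeroes on average (Lemma \ref{cluster}).

\subsection{Number of real zeroes}

Let $\xi$ be real. In the gaussian case $\E N_\R$ equals $\frac2\pi\log n+O(1)$ for Kac polynomials, $\sqrt n$ for elliptic polynomials and $(\frac2\pi+o(1))\sqrt n$ for flat polynomials; see \cite{EK}.

For Kac polynomials, Ibragimov and Maslova \cite{IM} obtained $(\frac2\pi+o(1))\log n$ in the domain of attraction of the normal law. The error term $O(1)$ is known when $\E|\xi|^{2+p}<\infty$ for some $p>0$ \cite{NNV,DNV}, and under this hypothesis Lam and Nguyen \cite{LN} showed that the constant term converges.

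For the other two models, Tao and Vu \cite{TV} obtained the error $O(n^{1/2-c})$ under the same hypothesis, and Flasche and Kabluchko \cite{FK} found the leading term on bulk intervals assuming only finite variance. For flat polynomials with subgaussian atoms, Aguirre, Nguyen and Wang \cite{ANW} found a non-universal correction of order $\log n$ on $[0,(1-c)\sqrt n]$. They leave open the edge of the spectrum and the elliptic model.

\subsection{Correlation functions and universality}

The $k$-point correlation function $\rho^{(k)}$ is the intensity measure of $k$-tuples of zeroes with distinct indices. For real polynomials, the mixed function $\rho^{(k,l)}$ counts $k$ real zeroes and $l$ zeroes in the upper half-plane. Local universality asserts that, at scale $\ell(z)$, these measures are nearly the same for $f_\xi$ and $f_g$.

After the work of Bleher and Di \cite{BD} on smooth atom distributions, this was proved by Tao and Vu \cite{TV}. They assume $\E|\xi|^{2+p}<\infty$, use smooth test functions, require $L(z)\geq n^\eps$ (and $|z|\le\sqrt n+O(1)$ in the flat case), and obtain an error $O(n^{-c})$. Do, Nguyen and Vu \cite{DNV} and Nguyen and Vu \cite{NV} extended the theory to many other models and to all scales. They keep the moment hypothesis, and the exponent remains very small: in the real case of \cite{NV} it is a multiple of $10^{-9}p(k+l)^{-4}$. Under finite variance alone, local zero processes are known to converge in distribution in various models \cite{LMS,Sh,IKM}. That gives neither a rate nor, by itself, convergence of correlation functions.

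We prove local universality under finite variance alone, with the optimal rate. The proof regards a local statistic as a function of the first $d$ Taylor coefficients of $f$ at the reference points, where $d$ is a small multiple of $\log L$, and splits this function by frequency. Low frequencies are handled by Lindeberg swapping. Losses of size $C^d$ are harmless there, because the $d$-th coefficient rarely affects the statistic. High frequencies matter only if they resonate with a root of unity, and we control those using the fact that $f$ and $e^Qf$ have the same zeroes.

Several ingredients have precedents. Lindeberg swapping for zeroes comes from \cite{TV}, and Tur\'an-type inequalities were brought to the subject in \cite{NV}. Edgeworth expansions for real zeroes appear in \cite{BCP,DNN,ANW}. The use of Dirichlet approximation and finite differences to bound characteristic functions follows Cook and Nguyen \cite{CN}. Stability of zero counts under perturbation is a standard tool; see for instance \cite{AN}.

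\subsection{Notation}

We write $X\ll Y$ or $X=O(Y)$ if $|X|$ is at most a constant times $Y$, and $X\asymp Y$ if $X\ll Y\ll X$. Constants may depend on the law of $\xi$ and on $k$ and $\eps$, but never on $n$, the reference points or the test sets. The disk of radius $r$ about $z$ is $B(z,r)$. The \emph{spectrum} of a bounded function on a Euclidean space is the support of its Fourier transform.

\section{Sharp universality for the classical ensembles}

Define
$$\delta(L):=\E\min\Big(|\xi|^2,\frac{|\xi|^4}L\Big),\qquad
\delta_*(L):=\E\min\Big(\sqrt L\,|\xi|,\frac{|\xi|^4}L\Big).$$
For $L\ge1$ we have $1/L\ll\delta_*(L)\le\delta(L)\le1$, and $\delta(L)\to0$ as $L\to\infty$. If $\E|\xi|^{2+p}<\infty$, then $\delta(L)=o(L^{-p/2})$ when $0\le p<2$, and $\delta(L)=O(1/L)$ when $p=2$.

\subsection{Flat and elliptic polynomials}

\begin{theorem}[Sharp two moment theorem; flat and elliptic case]\label{main}
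Let $f_\xi$ be a flat or elliptic polynomial and let $k\ge1$. Let $z_1,\dots,z_k\in\C$ satisfy $L:=\min_jL(z_j)\ge1$, and let $B_j\subset B(z_j,\ell(z_j)/10)$ be convex Borel sets. Then
\begin{equation}\label{goal}
\E\prod_{j=1}^kN_{B_j}(f_\xi)-\E\prod_{j=1}^kN_{B_j}(f_g)=O(\delta(L)).
\end{equation}
If $\xi$ is real, $k=1$ and $B_1\subset\R$, then $\delta$ may be replaced by $\delta_*$.
\end{theorem}

The sets may overlap and may be real intervals, so the real and complex cases are covered together. In the bulk $L\asymp\sqrt n$, so the error is $O(n^{-p/4})$ under $2+p$ moments, for $p\le2$ and every $k$.

\subsection{Kac polynomials}

\begin{theorem}[Sharp two moment theorem; Kac case]\label{kac}
Let $f_\xi$ be a Kac polynomial, let $\eps>0$, and let $z_j,B_j,L$ be as above. Let $\Omega_0$ be the set of roots of unity of degree at most $6k$ over $\mathbb Q$ that lie within $n^{-1+\eps}$ of some $z_j$. Then both assertions of Theorem \ref{main} hold with an additional error $O(\cE)$, where
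$$\cE:=\begin{cases}
0&\text{if }\Omega_0=\emptyset,\\
L^{-1/2+\eps}&\text{if $\Omega_0$ contains $1$ or $-1$ and $\xi$ is supported on a line},\\
L^{-1+\eps}&\text{otherwise.}
\end{cases}$$
\end{theorem}

We set $\cE:=0$ for the other two models.

\begin{corollary}[Correlation functions]\label{corr}
Let $G:\C^k\to\C$ be supported in $[-\frac1{20},\frac1{20}]^{2k}$, with continuous derivatives up to order $2k$ bounded by $1$. Let $\zeta_i$ denote the zeroes of $f$. For each of the three models, the quantity
$$\E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}G\Big(\frac{\zeta_{i_1}-z_1}{\ell(z_1)},\dots,\frac{\zeta_{i_k}-z_k}{\ell(z_k)}\Big)$$
changes by $O(\delta(L)+\cE)$ when $f_\xi$ is replaced by $f_g$. The same holds if some of the $\zeta_{i_j}$ are restricted to $\R$ and the others to the upper half-plane.
\end{corollary}

\begin{proof}
Apply the fundamental theorem of calculus in each of the $2k$ real variables. This writes $G$ as an integral, against a measure of bounded mass, of indicators of products of rectangles. For such an indicator, inclusion-exclusion expresses the sum through products of at most $k$ counts in intersections of the rectangles, possibly intersected with $\R$ or with the half-plane. All these sets are convex.
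\end{proof}

After a partition of unity, this gives the two moment theorems of \cite{TV} for any fixed atom distribution, with the rate $\delta(L)+\cE$.

\subsection{Real zeroes}

\begin{theorem}[Number of real zeroes]\label{real}
Let $\xi$ be real, with mean zero and variance one.
\begin{itemize}
\item[(i)] For Kac polynomials, $\E N_\R=\frac2\pi\log n+O(1)$.
\item[(ii)] For flat and elliptic polynomials and any interval $I\subset\R$,
$$\E N_I(f_\xi)=\E N_I(f_g)+O\Big(\sum_{1\le m\le\sqrt n}\delta_*(m)\Big).$$
The error is $o(n^{1/2-p/4})$ if $\E|\xi|^{2+p}<\infty$ with $0\le p<2$.
\item[(iii)] Suppose $\E\xi^4<\infty$. Put $\kappa_3:=\E\xi^3$, $\kappa_4:=\E\xi^4-3$ and
$c_\xi:=\pi^{-3/2}\big(\frac{\sqrt2}{216}\kappa_3^2-\frac1{32}\kappa_4\big)$. Then
\begin{align*}
\E N_\R&=\sqrt n+(c_\xi+o(1))\log n&&\text{(elliptic)},\\
\E N_\R&=\frac2\pi\sqrt n+\Big(\frac1{2\pi}+\frac{c_\xi}2+o(1)\Big)\log n&&\text{(flat)}.
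\end{align*}
\end{itemize}
\end{theorem}

\begin{remark}
On the positive axis, the local formula \eqref{density} behind (iii) has the same shape as the one in \cite{ANW}. However, our coefficients of $\kappa_4$ and $\kappa_3^2$ are $-\frac1{64}\pi^{-3/2}$ and $\frac{\sqrt2}{216}\pi^{-3/2}$, whereas \cite{ANW} displays $-\frac7{192}\pi^{-3/2}$ and $\frac{\sqrt2}{12}\pi^{-3/2}$. Our first coefficient is confirmed by an independent calculation in Section \ref{sharp-sec}.
\end{remark}

\subsection{Optimality}

\begin{proposition}[Lower bounds]\label{sharp}
Fix one of the three models, and let $k=1$.
\begin{itemize}
\item[(i)] Let $0\le p<2$, and let $\vartheta(L)>0$ tend to zero as $L\to\infty$. There is a real $\xi$ with $\E|\xi|^{2+p}<\infty$ for which the left side of \eqref{goal} has magnitude at least $\vartheta(L)L^{-p/2}$ along a sequence of degrees and real intervals with $L\to\infty$ and $\cE=0$.
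\item[(ii)] There is a real $\xi$ with all moments finite for which this magnitude is $\gg1/L$ along such a sequence.
\item[(iii)] For Kac polynomials with $\xi$ uniform on $\{-1,1\}$ and $n\equiv3\pmod4$, it is $\gg n^{-1/2}$ for $B_1=\{1\}$ and $\gg n^{-1}$ for $B_1=\{\ii\}$.
\end{itemize}
\end{proposition}

Thus the exponents in Theorems \ref{main} and \ref{kac} are optimal, and no rate holds uniformly under finite variance. We have not removed the factor $L^\eps$ from $\cE$. We also do not claim that $\cE$ is optimal for smooth test functions.

\section{Local coordinates and non-clustering}

If $\xi$ is supported on a line, we rotate it to be real and put $\K:=\R$. Otherwise put $\K:=\C$. We give $\K$ and $\K^{n+1}$ their standard real inner products.

Let $\xi'$ be an independent copy of $\xi$ and let $M$ be a large constant. If $|\xi-\xi'|\le2M$, put $\xi^\circ:=(\xi+\xi')/2$ and $h:=(\xi-\xi')/2$. Otherwise put $\xi^\circ:=\xi$ and $h:=0$. With $\epsilon$ an independent random sign, we have
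\begin{equation}\label{split}
\xi\overset{d}=\xi^\circ+\epsilon h,\qquad |h|\le M,\qquad \E\langle h,u\rangle^2\gg|u|^2\quad(u\in\K).
\end{equation}
We decompose every coefficient, gaussian or not, in this way.

Fix $z=|z|e^{\ii\theta}$ with $L=L(z)\ge1/2$. Interpolate $c_i$ to real $x\in[0,n]$ with the Gamma function. Let $\mu$ maximize $c_x|z|^x$ (taking $\mu\in\{0,n\}$ in the Kac case), and put $a(x):=c_x|z|^x/(c_\mu|z|^\mu)$.

\begin{lemma}[Shape of the coefficients]\label{shape}
The function $\log a$ is concave, and the following hold.
\begin{itemize}
\item[(i)] $|a^{(b)}(x)|\ll_bL^{-b}e^{-c|x-\mu|/L}$ for all $b\ge0$.
\item[(ii)] $a(i)\ge(2m)^{-Cm}$ whenever $m\ge1$ and $|i-\mu|\le m$.
\item[(iii)] If $L$ is large, then $a\ge1/e$ on an interval of length $\asymp L$ containing $\mu$, the \emph{main interval}. In the flat and elliptic cases, also $\mu\gg L^2$.
\end{itemize}
\end{lemma}

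\begin{proof}
In the Kac case $a(x)=|z|^{x-\mu}$, and all claims are clear. In the other cases we use Stirling's formula. It gives $a(x)\ll e^{-c|x-\mu|/L}$, and, for large $L$, it gives $\mu\gg L^2$ (and $n-\mu\gg L^2$ in the elliptic case). For $|x-\mu|\le cL^2$ we get
$$(\log a)'\ll L^{-1}(1+|x-\mu|/L),\qquad(\log a)^{(b)}\ll_bL^{-b}\quad(b\ge2).$$
For the remaining $x$, every derivative of $\log a$ is $O_b(\log(2+|x-\mu|))$. Powers of this quantity and of $L$ are absorbed by half of the exponential factor. This proves (i), and (iii) follows. For (ii), the explicit ratios $a(i+1)/a(i)$ lie between $(2m)^{-C}$ and $(2m)^C$ in the stated range.
\end{proof}

Put $s_i:=(i-\mu)/L$. Up to a non-vanishing factor, $f(ze^{w/L})$ equals
\begin{equation}\label{F}
F(w):=\sum_{m\ge0}F_mw^m,\qquad F_m:=\sum_i\xi_i\phi_m(i),\qquad
\phi_m(i):=\frac{a(i)e^{\ii\theta i}}{\sqrt L}\frac{s_i^m}{m!}.
\end{equation}
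Lemma \ref{shape}(i) gives $\|\phi_m\|_{\ell^2}\le C^{m+1}$. Hence $\E\sup_{|w|\le4r_*}|F|\ll1$ for a small constant $r_*>0$.

\begin{lemma}[Non-clustering]\label{cluster}
The number $\nu$ of zeroes of $F$ in $|w|\le r_*$ satisfies $\E\nu^b\ll_b1$ for every $b$. The expected number of zeroes of $f$ in $\{L(z)<1\}$ is $O(1)$.
\end{lemma}

\begin{proof}
By Jensen's inequality for zeroes, $\nu\ll\log(\sup_{|w|\le4r_*}|F|/\sup_{|w|\le r_*}|F|)$. The Kolmogorov--Rogozin inequality, applied on the main interval, gives $\P(|F(0)|\le t)\ll t+L^{-1/2}$. Therefore
\begin{equation}\label{tail1}
\P(\nu\ge Ct)\ll e^{-t}+L^{-1/2}.
\end{equation}

Next let $1\le m\le n$, and take $m$ consecutive indices within distance $m$ of $\mu$. Condition on everything except the signs $\epsilon_i$ of those among them with $|h_i|\ge c$. Two different choices of these signs change $F$ by $e^{s_{i_0}w}\Pi(e^{w/L})$, where $i_0$ is the first index and $\Pi$ is a polynomial of degree less than $m$. By Lemma \ref{shape}(ii), some coefficient of $\Pi$ has size $\gg L^{-1/2}(2m)^{-Cm}$. Cauchy's estimates at the point $1$ then show that the change has supremum at least $\exp(-Cm^2\log(2+L))$ on $|w|\le r_*$. So at most one choice of signs makes $\sup_{|w|\le r_*}|F|$ less than half of this. Averaging, we obtain
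\begin{equation}\label{tail2}
\P\big(\nu\ge Cm^2\log(2+L)\big)\ll e^{-cm}.
\end{equation}
This is trivial for $m>n$. Using \eqref{tail1} for $t\le\log^5(2+L)$ and \eqref{tail2} beyond proves the first claim.

For large $n$, the region $L(z)<1$ consists of a disk $|z|<\rho$ and a neighborhood of infinity. We have $\E\sup_{|z|\le1.1\rho}|f|\ll1$. If $i$ is the first index with $|\xi_i|\ge c$, then $\sup_{|z|\le\rho}|f|\ge(2i+2)^{-C(i+1)}$. This index has exponential tails, and it fails to exist with probability $O(e^{-cn})$. Jensen's inequality now bounds the expected number of zeroes in the disk. Near infinity, apply the same argument to $z^nf(1/z)/c_n$.
\end{proof}

\subsection{Parameters and a reduction}

We may assume $\eps<1/10$. Put
$$\alpha:=\eps/100,\qquad\alpha_0:=\min\big(\alpha/10,\ 1/(1200k)\big),\qquad d_1:=\lfloor\alpha_1\log L\rfloor .$$
From now on $C$ and $c$ denote constants that depend only on $k,\xi,\eps$. We choose $\alpha_1>0$ so small that every factor $C^{d_1}$ below is at most $L^{\alpha_0}$. We then choose $r>0$ so small that $Cr<1/2$ and $(Cr)^{d_1}\le L^{-10}$ for every $C$ below. Implied constants may depend on $\alpha_1$ and $r$, but not on the integer $d\le d_1$. By Lemma \ref{cluster}, Theorems \ref{main} and \ref{kac} are trivial for bounded $L$, so we assume that $L$ is large.

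Cut each $B_j$ by a grid into $O(1)$ convex pieces of diameter at most $r\ell(z_j)/100$. By multilinearity we may assume that each $B_j$ is a single non-empty piece. We move $z_j$ to a point of $B_j$, except that when $\K=\R$ and $B_j$ is within $r\ell(z_j)/100$ of the real axis, we move $z_j$ to a nearest real point. In the latter case we call the index $j$ \emph{real}. The numbers $L_j:=L(z_j)$ change by bounded factors.

Let $F_j,F_{j,m},\phi_{j,m},\mu_j,\theta_j$ be the objects above at $z_j$. We regard $B_j$ as a subset of $|w|\le r$ in the $j$-th coordinate, and write $\Phi(G):=\prod_jN_{B_j}(G_j)$ for a tuple of functions $G=(G_j)$.

In the Kac case, call a point \emph{close} if it is within $L^\alpha/n$ of some $z_j$ or $\overline{z_j}$. Let $\Omega$ be the set of close roots of unity of degree at most $6k$. Then $|\Omega|\le2k$. A center that is near the unit circle in this sense was moved by only $O(L^\alpha/n)$, so $\Omega\subset\Omega_0\cup\overline{\Omega_0}$. In the other cases put $\Omega:=\emptyset$.

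\section{Delocalization and stability}

Let $W_d\subset\K^{n+1}$ be the orthogonal complement of the common kernel of the linear maps $F_{j,m}$ with $j\le k$ and $m<d$. Define $\cR$ in the same way from the maps $y_\omega:=n^{-1/2}\sum_i\xi_i\omega^i$ with $\omega\in\Omega$. Put $W_*:=W_{d_1}+\cR$.

In this section and the next, $W$ is either $W_d$ with $d\le d_1$, or $W_*$ with $d=d_1$. Its real dimension is $D\ll d$, and $P$ is the orthogonal projection onto it. Let $\beta_i$ be the maximum of $|u_i|$ over unit vectors $u\in W$. This is also the norm of the map $x\mapsto P(xe_i)$ on $\K$, so $\sum_i\beta_i^2\le D$.

\begin{lemma}[Delocalization]\label{deloc}
We have $\beta_i^2\le C^d/L$ for all $i$. If $k=1$, the index $1$ is real and $W=W_d$, then also $\sum_i\beta_i\le C^d\sqrt L$.
\end{lemma}

\begin{proof}
Every $u\in W$ has the form $u_i=c_iE(i)$, where $E$ is an exponential polynomial. It has $D'\le Cd$ frequencies $\lambda$, counted with multiplicity, taken from the $z_j$, the $\overline{z_j}$ and $\Omega$. Let $[\rho_1,\rho_2]$ be the smallest interval containing their moduli. Since $L(\rho)$ is unimodal, $L(\rho)\ge L$ on this interval. So there is an integer $H\ge cL$ such that, for each $\rho\in[\rho_1,\rho_2]$, at least $2H$ of the numbers $c_i\rho^i$ are within a factor $e$ of the largest.

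Fix $i$. Set $c_j:=0$ for $j\notin[0,n]$, and define
$$\rho_+:=(c_i/c_{i+H})^{1/H}\in(0,\infty],\qquad\rho_-:=(c_{i-H}/c_i)^{1/H}\in[0,\infty).$$
By log-concavity, $\rho_-\le\rho_+$, and
$$c_{i+l}\ge c_i\rho_+^{-l},\qquad c_{i-l}\ge c_i\rho_-^l\qquad(0\le l\le H).$$
No $\rho\in[\rho_1,\rho_2]$ lies strictly between $e^{1/H}\rho_-$ and $e^{-1/H}\rho_+$. Otherwise both numbers $c_{i\pm H}\rho^{i\pm H}$ would be less than $c_i\rho^i/e$, contradicting the choice of $H$. Hence one of the following holds:
$$\rho_1\ge e^{-1/H}\rho_+,\qquad\rho_2\le e^{1/H}\rho_-,\qquad\rho_+\le e^{2/H}\rho_-.$$

Let $T$ be the shift and let $1\le q\le H/D'$. Then $\prod_\lambda(T^q-\lambda^q)$ annihilates $E$. In the first case, solve this recurrence for its first term, to get
$$|E(i)|\le\sum_{m=1}^{D'}\binom{D'}m\rho_1^{-mq}|E(i+mq)|.$$
In the second case, solve for the last term. In the third case, write the recurrence for $\rho_+^{-l}E(i+l)$, center it at a coefficient of largest modulus, and use $c_{i+l}\rho_+^l\ge e^{-2}c_i$ for $|l|\le H$. In every case
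$$|u_i|\le C^d\max_{1\le|m|\le D'}|u_{i+mq}|.$$
Square this and sum over $q$. Each index appears on the right at most $2D'$ times, which gives the first claim.

For the second claim, $u_i=\pm a(i)\Pi(s_i)$ with $\deg\Pi<d$. Let $|u|=1$. Lagrange interpolation at $d$ equally spaced integers of the main interval, with the first claim, gives $|\Pi(s)|\le(Cd(1+|s|))^dL^{-1/2}$. Thus $\beta_i\le C^de^{-c|s_i|}L^{-1/2}$ when $|s_i|\ge d^2$. Use the first claim for the other $O(d^2L)$ indices.
\end{proof}

Fix an orthonormal basis of $W$. For $\Psi:W\to\C$ define
$$\|\Psi\|_*:=\sup_{y\in W}\frac1{1+|y|}\int_W|\Psi(x+y)|\gamma(x)\,dx,\qquad\gamma(x):=\prod_{l=1}^D(1+x_l^2)^{-2}.$$
Note that $\|\Psi\|_*\le C^d\|\Psi\|_\infty$ and $\|1_{|x|>t}\|_*\le C^d/t$.

For $x\in W$, let $J_dx$ be the tuple of polynomials $\sum_{m<d}F_{j,m}w^m$, computed with coefficient vector $x$. Put $\Theta_d(x):=\Phi(J_dx)$. This function is even and takes values in $[0,d^k]$.

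Consider tuples $G$ that are holomorphic on $|w|\le2r$, with $G_j$ real on the real axis when $j$ is real. Let $\|G\|$ be the supremum norm on this disk. Put $H_j:=(\Re G_j,\Im G_j/\Im w)$ for real $j$, extended continuously to the real axis, and $H_j:=G_j$ otherwise. For real $j$, the map $H_j$ vanishes exactly at the non-real zeroes and the multiple real zeroes of $G_j$. The \emph{margin} $\m(G)$ is the minimum, over all $j$, of $|H_j|$ on $\partial B_j$ and, for real $j$, of $|G_j|$ at the endpoints of $B_j\cap\R$.

\begin{lemma}[Stability]\label{stab}
\begin{itemize}
\item[(i)] $|\m(G)-\m(G')|\ll\|G-G'\|$. If $\|G-G'\|$ is less than a sufficiently small multiple of $\m(G)$, then $\Phi(G)=\Phi(G')$.
\item[(ii)] If $U$ is a tuple as above with $\|U\|,\|1/U\|\ll1$, then $\m(UG)\asymp\m(G)$.
\item[(iii)] There is a constant $d_0$, depending on $r$, such that $\|1_{\m(J_dx)\le\eta}\|_*\ll C^d\eta$ for $d\ge d_0$ and $0<\eta<1$.
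\end{itemize}
\end{lemma}

\begin{proof}
(i) The first claim follows from Cauchy's estimates. It shows that the margin stays positive on the segment from $G$ to $G'$. Along this segment the zeroes move continuously. A zero can lie on $\partial B_j$ only if $j$ is real and the zero is real, simple, and not an endpoint of $B_j\cap\R$. Such a zero stays real at nearby times, so it neither enters nor leaves $B_j$.

(ii) Multiplication by $U_j$ acts on $H_j(w)$ by a bounded matrix, and so does multiplication by $1/U_j$.

(iii) We first check that, for $w\in\partial B_j$, the linear map $x\mapsto H_j(w)\in\R^2$ attached to $J_dx$ has both singular values $\gg1$. There are three cases.

If $\K=\C$, the map is complex linear and equals $F_{j,0}+O(Cr|x|)$.

If $j$ is real, it equals $(F_{j,0},F_{j,1})+O(Cr|x|)$, and this pair is non-degenerate by Lemma \ref{shape}(iii).

Otherwise $\K=\R$, and the point with coordinate $w$ has argument $\theta$ at distance $\gg1/L_j$ from $\pi\mathbb Z$. The sum of $\cos^2(i\theta+\varphi)$ over the main interval is then $\gg L_j$ for every $\varphi$. So $F_j(w)$ is non-degenerate, and truncation changes it by $O((Cr)^d)$ in operator norm. This is negligible for $d\ge d_0$.

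By the Cauchy--Binet formula, some $2\times2$ minor of the map is $\gg1/D$. Integrating first in those two coordinates gives, for each $y$,
$$\int1_{|H_j(w)|\ll\eta}\,(1+|x|)^2\gamma(x)\,dx\ll C^d\eta^2,$$
where $H_j$ is evaluated at $x+y$.

Consider the region $2^l\le1+|x+y|<2^{l+1}$. There $H_j$ is $O(2^l)$-Lipschitz in $w$, and $1+|x|\ge2^l/(1+|y|)$. Since $B_j$ was convex in the original coordinate, $\partial B_j$ has an $\eta2^{-l}$-net with $O(2^l/\eta)$ points. So the part of this region on which $\min_{\partial B_j}|H_j|\le\eta$ has $\gamma$-measure
$$\ll C^d\eta\,2^l\min\big(1,4^{-l}(1+|y|)^2\big).$$
The sum over $l$ is $O(C^d\eta(1+|y|))$. Each endpoint contributes $O(C^d\eta)$, by integrating first in one coordinate.
\end{proof}

We have $\|J_dx-J_{d-1}x\|\ll(Cr)^d|x|$. So $\Theta_d(x)\ne\Theta_{d-1}(x)$ forces $|x|>(Cr)^{-d/2}$ or $\m(J_dx)\ll(Cr)^{d/2}$. After enlarging $C$, we conclude that
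\begin{equation}\label{tele}
\|\Theta_d-\Theta_{d-1}\|_*\ll(Cr)^{d/2}\qquad\text{on }W_d,\quad d_0<d\le d_1 .
\end{equation}

\section{Replacement at low frequencies}\label{low-sec}

A \emph{hybrid} is a vector $Y=P(\zeta_0,\dots,\zeta_n)$, where the $\zeta_i$ are independent and each is distributed as $\xi$ or as $g$, except that up to three of them may be zero. We write $X_\xi$ and $X_g$ for the two pure hybrids. Decompose $\zeta_i=\zeta_i^\circ+\epsilon_ih_i$ as in \eqref{split}, and put
$$S(t):=\sum_i\E\sin^2\langle h_i,t_i\rangle\qquad(t\in W\subset\K^{n+1}).$$
Then $\sqrt S$ is subadditive and $S(t)\le M^2|t|^2$. If $|t|\ll L^{1/2-\alpha}$, then $\max_i|t_i|=o(1)$ by Lemma \ref{deloc}. Hence
\begin{equation}\label{Slow}
S(t)\ge c|t|^2-3\qquad\text{for }|t|\ll L^{1/2-\alpha}.
\end{equation}

\begin{lemma}[Smoothing]\label{smooth}
Let $Y$ be a hybrid, and let $\Psi:W\to\C$ be bounded and continuous with spectrum $\Sigma$.
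\begin{itemize}
\item[(i)] If $\Sigma\subset\{|t|\le L^{1/4}\}$, then every derivative of $y\mapsto\E\Psi(Y+y)$ of order at most $10$, in unit directions, is bounded by $C^d(1+|y|)\|\Psi\|_*$.
\item[(ii)] If $\Sigma\subset\{|t|\le L^2\}$ and $S\ge\log^3L$ on $\Sigma$, then $\E\Psi(Y)\ll L^{-10}\|\Psi\|_\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Convolve the indicator of $\Sigma+[-1,1]^D$ with a product bump function of integral one supported in $[-\frac12,\frac12]^D$. The result $\chi$ equals $1$ near $\Sigma$ and is supported in $\Sigma^+:=\Sigma+[-2,2]^D$. Its derivatives of order at most four in each variable are bounded by $C^d$.

Condition on the $\zeta_i^\circ$ and the $h_i$. Then $Y-P\zeta^\circ$ has characteristic function $\varphi(t)=\prod_i\cos\langle h_i,t_i\rangle$. An $m$-th derivative of the conditional expectation of $\Psi(Y+y)$ equals
$$\int\Psi(x+y+P\zeta^\circ)\,\varrho(x)\,dx,$$
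where the Fourier transform of $\varrho$ is $\chi\varphi$ times $m$ linear factors.

For real $u$ and complex $|v|\le1$ we have $|\cos(u+v)|^2\le\exp(-\frac12\sin^2u+C|v|^2)$. Moving $t$ within a complex unit polydisk changes the arguments of the cosines by numbers $v_i$ with $|v_i|\le2M\beta_i\sqrt D\le1$ and $\sum_i|v_i|^2\le2M^2D$. Cauchy's estimates therefore bound the derivatives of $\varphi$ of order at most four in each variable by
$$C^d\exp\Big(-\frac14\sum_i\sin^2\langle h_i,t_i\rangle\Big).$$
Multiplying $\varrho$ by $1/\gamma$ amounts to applying $\prod_l(1-\partial_l^2)^2$ to its Fourier transform. Hence
$$|\varrho(x)|\le C^dZ\gamma(x),\qquad Z:=\int_{\Sigma^+}(1+|t|)^m\exp\Big(-\frac14\sum_i\sin^2\langle h_i,t_i\rangle\Big)dt .$$
So the conditional derivative is at most $C^dZ\|\Psi\|_*(1+|y|+|P\zeta^\circ|)$.

Now $\E|P\zeta^\circ|^2\le\E|Y|^2\le D$. Minkowski's inequality, independence, and the bound $e^{-u/2}\le1-u/3$ on $[0,1]$ give
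$$(\E Z^2)^{1/2}\le\int_{\Sigma^+}(1+|t|)^me^{-S(t)/6}\,dt .$$
In case (i) this integral is at most $C^d$, by \eqref{Slow}. In case (ii) we have $S\ge\frac12\log^3L-CD$ on $\Sigma^+$, which has volume $\exp(O(\log^2L))$. Both claims follow from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}[Replacement principle]\label{replace}
Let $\Psi:W\to\C$ be bounded, continuous and even, with spectrum in $\{|t|\le L^{1/4}\}$. Then
$$\E\Psi(X_\xi)-\E\Psi(X_g)\ll C^d\delta(L)\|\Psi\|_* .$$
Under the hypotheses of the second part of Lemma \ref{deloc}, the same holds with $\delta_*$ in place of $\delta$ and $\sigma_0g$ in place of $g$, where $\sigma_0^2:=\E\xi^21_{|\xi|\le\sqrt L}$.
\end{proposition}

\begin{proof}
Normalize $\|\Psi\|_*=1$ and write $\delta=\delta(L)$. Let $Y$ be a hybrid with $\zeta_i=0$. Put $\psi(y):=\E\Psi(Y+y)$ and $v(x):=P(xe_i)$. We expand $\psi(v(x))$ about $0$ using Lemma \ref{smooth}(i).

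If $|x|\le\sqrt L$, we expand to third order. The remainder is $O(C^d\beta_i^4|x|^4)=O(C^d\beta_i^2|x|^4/L)$. If $|x|>\sqrt L$, we expand to second order. The remainder is $O(C^d\beta_i^2|x|^2)$, by Taylor's theorem when $|v(x)|\le1$ and by bounding each term separately otherwise. Since $\xi$ and $g$ match to second order and $g$ is symmetric,
\begin{equation}\label{swap}
\E\psi(v(\xi))-\E\psi(v(g))=\tfrac16\E\big(\nabla^3\psi(0)[v(\xi)^{\otimes3}]1_{|\xi|\le\sqrt L}\big)+O(C^d\beta_i^2\delta).
\end{equation}
By Cauchy--Schwarz, $\beta_i^3\E|\xi|^31_{|\xi|\le\sqrt L}\le C^d\beta_i^2\delta^{1/2}$.

Sum \eqref{swap} over $i$. This shows that $\E\Psi(Y)$ changes by $O(C^d\delta^{1/2})$ when all the non-zero coordinates of a hybrid with at most two zero coordinates are made gaussian. The same argument applies to any derivative of $\Psi$ of order at most six. The third derivatives of $\Psi$ are odd, so they have mean zero at a gaussian hybrid. Hence $\nabla^3\psi(0)=O(C^d\delta^{1/2})$ when $i$ is the only zero coordinate. Inserting this in \eqref{swap} and summing again proves the first claim.

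For the second claim, expand $\psi(v(\xi))$ only to first order when $|\xi|>\sqrt L$, with remainder $O(C^d\beta_i|\xi|)$. The second order terms match by the choice of $\sigma_0$. These remainders sum to $O(C^d\sqrt L\,\E|\xi|1_{|\xi|>\sqrt L})=O(C^d\delta_*(L))$. The rest of the argument is unchanged.
\end{proof}

Fix an even Schwartz function $\kappa$ on $\R$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For a subspace $V$ with an orthonormal basis and $T\ge1$, let $K_{V,T}(x):=\prod_lT\kappa(Tx_l)$ on $V$. Convolution with this kernel increases $\|\cdot\|_\infty$ and $\|\cdot\|_*$ by a factor of at most $C^d$.

Let $K:=K_{W_*,\log^2L}$, in a basis adapted to the flag $W_1\subset\dots\subset W_{d_1}\subset W_*$. Put $\Theta:=\Theta_{d_1}$, and define
$$I(\xi):=\E(\Theta*K)(X_\xi).$$
Write $\Theta=\Theta_{d_0}+\sum_{d_0<d\le d_1}(\Theta_d-\Theta_{d-1})$. The $d$-th term depends only on the projection to $W_d$. Since $K$ is a product, we may apply Proposition \ref{replace} to that term in the space $W_d$. By \eqref{tele} and the choice of $r$,
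\begin{equation}\label{low}
I(\xi)-I(g)\ll\delta(L)\Big(1+\sum_dC^d(Cr)^{d/2}\Big)\ll\delta(L).
\end{equation}
If $k=1$ and the index $1$ is real, we obtain in the same way
\begin{equation}\label{low*}
I(\xi)-I(\sigma_0g)\ll\delta_*(L).
\end{equation}

\section{Resonant frequencies}

In this section and the next, $W=W_*$, $d=d_1$ and $X=X_\xi$, and $S$ refers to this hybrid. The arguments apply equally to $g$, and to $\sigma_0g$ uniformly in $\sigma_0\in[\frac12,1]$.

Let $Jx$ be the list of the numbers $F_{j,m}$ with $m<d$ and $y_\omega$ with $\omega\in\Omega$. We also write $Jx$ for the tuple of polynomials $J_dx$. The real-linear map $J$ has norm at most $C^d$. Define
$$\Sigma_*:=\{J^T\tau+t'':\ |\tau|\le L^{5/4},\ t''\in W,\ |t''|\le\log L\}.$$

\begin{lemma}[Inverse theorem]\label{inverse}
If $t\in\Sigma_*$ and $S(t)\le L^{\alpha_0}$, then $\operatorname{dist}(t,\cR)\ll L^{\alpha_0/2}$.
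\end{lemma}

\begin{proof}
By subadditivity we may assume $t=J^T\tau$ and $S(t)\ll L^{\alpha_0}$. The support of the variable $h$ in \eqref{split} spans $\K$. By Markov's inequality, applied in small disks about one or two points of this support, there is a uniformly non-degenerate real basis of $\K$ whose elements $h$ satisfy $\sum_i\sin^2\langle h,t_i\rangle\ll L^{\alpha_0}$. Fix such an $h$ and write
$$u_i:=\langle h,t_i\rangle/\pi=m_i+e_i,\qquad m_i\in\mathbb Z,\quad|e_i|\le\tfrac12,\quad\sum_ie_i^2\ll L^{\alpha_0}.$$
It suffices to show that $m$ is within $O(L^{\alpha_0/2})$, in $\ell^2$, of the span of the sequences $\omega^i$ with $\omega\in\Omega$.

By \eqref{F} and Lemma \ref{shape}(i),
\begin{equation}\label{amp}
u_i=\Re\sum_jA_j(i)e^{\ii\theta_ji},\qquad|A_j^{(b)}(x)|\ll_bL^{1.3}L_j^{-1/2-b}e^{-c|x-\mu_j|/L_j}.
\end{equation}
There are at most $3k$ terms. Those coming from $\Omega$ have constant amplitude, and for them we put $L_j:=n$ and $\mu_j:=0$. In particular $\max_i|m_i|\ll L^{0.8}$ and $\sum_im_i^2\ll L^{2.6}$.

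\emph{Step 1: $m$ is periodic.} Put $\alpha_2:=1/(600k)$ and $B:=1200k$. By Dirichlet's theorem there is an integer $1\le q\le L^{0.01}$ with $|e^{\ii q\theta_j}-1|\ll L^{-2\alpha_2}$ for all $j$. For $1\le l\le L^{\alpha_2}$, it follows from \eqref{amp} that the $B$-th differences of $u$ with step $lq$ are $O(L^{0.8-B\alpha_2})=O(L^{-1})$. Reducing modulo one gives
$$|e_i|\ll L^{-1}+\sum_{b=1}^B|e_{i\pm blq}|,$$
where the sign is chosen to keep the indices in $[0,n]$. Square and average over $l$. Since $\alpha_0\le\alpha_2/2$, we get $\max_i|e_i|=o(1)$.

The $B$-th differences of $m$ with step $q$ are thus integers of size $o(1)$, so they vanish. Hence $m$ is a polynomial of degree less than $B$ on each residue class modulo $q$. A non-constant such polynomial takes each value at most $B$ times, which would force $\sum_im_i^2\gg(n/q)^3\ge L^{2.97}$. Therefore $m$ has period $q$.

\emph{Step 2: flat and elliptic polynomials.} Here $\mu_j\gg L_j^2$, so \eqref{amp} gives $u_i=o(1)$ for $0\le i<q$. Hence $m=0$.

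\emph{Step 3: Kac polynomials.} Suppose $m\ne0$. Then $n/q\ll L^{2.6}$, so $n\le L^3$. Write $m_i=\sum_{\omega^q=1}\hat m(\omega)\omega^i$. Let $\psi$ be a smooth function of integral one supported in $[\frac13,\frac23]$. By Poisson summation,
$$\hat m(\omega)=\frac1n\sum_i(u_i-e_i)\omega^{-i}\psi(i/n)+O(L^{-10}).$$

Suppose that $\omega$ is not close. We claim that each term of \eqref{amp} contributes $O(L^{-10})$. If $L_j\le nL^{-\alpha/2}$, then $A_j(i)$ is negligible wherever $\psi(i/n)\neq0$, because $\mu_j\in\{0,n\}$. Otherwise $A_j$ is smooth at scale $nL^{-\alpha/2}$, and $|\omega-e^{\pm\ii\theta_j}|\gg L^\alpha/n$. (For the terms coming from $\Omega$ this distance is $\gg1/q$.) Repeated summation by parts then proves the claim. Applying Cauchy--Schwarz to $e$, we get
\begin{equation}\label{far}
\hat m(\omega)\ll L^{\alpha_0/2}n^{-1/2}\qquad\text{if $\omega$ is not close.}
\end{equation}

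The number $q\hat m(\omega)=\sum_{i<q}m_i\omega^{-i}$ is an algebraic integer. Its Galois conjugates are the numbers $q\hat m(\omega')$, with $\omega'$ conjugate to $\omega$. At most $2k$ of the $\omega'$ are close, and these give values of size at most $L^{0.82}$. By \eqref{far}, the others give values of size at most $L^{-0.48}$. If $\omega$ has degree greater than $6k$, the norm therefore has modulus less than one, and so $\hat m(\omega)=0$.

There are $O(1)$ roots of unity of degree at most $6k$. The close ones lie in $\Omega$, and by \eqref{far} each of the others contributes $O(L^{\alpha_0/2})$ to the $\ell^2$ norm of $m$.
\end{proof}

\section{Proof of the two moment theorems}

\subsection{Averaging over units}

Let $\mathcal Q$ be the real vector space of polynomials with coefficients in $\K$ and degree less than $|\Omega|$. It is trivial when $\Omega=\emptyset$. By interpolation, $Q\mapsto(Q(\omega))_{\omega\in\Omega}$ maps $\mathcal Q$ isomorphically onto the space of possible values of $y=(y_\omega)$.

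In the Kac case the elements of $W$ are exponential polynomials, and the shift $(u_i)\mapsto(u_{i+1})$ preserves $W$. It has norm $O(1)$, since the recurrence satisfied by $u$ and Lemma \ref{deloc} give $|u_{n+1}|\le C^dL^{-1/2}|u|$. Taking adjoints, we obtain commuting operators $A_Q$ on $W$, linear in $Q$ and of norm $O(|Q|)$, which represent multiplication of $f$ by $Q$. Thus $Je^{A_Q}=M_QJ$, where $M_Q$ multiplies each $y_\omega$ by $e^{Q(\omega)}$, multiplies the $j$-th polynomial by $\exp Q(z_je^{w/L_j})$, and truncates. For bounded $Q$, the operator $M_Q$ has bounded norm.

Fix a smooth, compactly supported probability density $\varpi$ on $\mathcal Q$, and put
$$\overline\Psi(x):=\int\Psi(e^{A_Q}x)\varpi(Q)\,dQ .$$
If $\Omega=\emptyset$, this means $\overline\Psi=\Psi$.

We also need a fine mollifier. Take an orthonormal basis of right singular vectors of $J$, with singular values $\sigma_l$, and put $T_l:=\max(\sigma_lL^{6/5},1)$. Let $K^+(x):=\prod_lT_l\kappa_+(T_lx_l)$, where $\kappa_+$ is a Schwartz probability density with spectrum in $[-1,1]$. Since $\kappa_+$ decays rapidly,
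\begin{equation}\label{fine}
\int_{|Jx|>L^{-1.15}}K^+(x)\,dx\ll L^{-10}.
\end{equation}
The spectrum of $K^+$ consists of vectors $J^T\tau+t''$ with $|\tau|\le\sqrt DL^{6/5}$ and $|t''|\le\sqrt D$. Since $Je^{A_Q}=M_QJ$, it follows that $\overline{\Xi*K^+}$ has spectrum in $\Sigma_*$ for every bounded $\Xi$.

Put $\cE':=L^{-2}$ if $\Omega=\emptyset$. Put $\cE':=L^{-1/2+10\alpha}$ if $\K=\R$ and $\Omega$ contains $1$ or $-1$. Put $\cE':=L^{-1+10\alpha}$ otherwise.

\begin{lemma}[Removal of high frequencies]\label{high}
Let $\Xi:W\to\C$ be bounded and measurable, and put $\Psi:=\Xi*K^+$. Then
$$\E\overline\Psi(X)=\E(\overline\Psi*K)(X)+O(\cE'\|\Xi\|_\infty).$$
\end{lemma}

\begin{proof}
Normalize $\|\Xi\|_\infty=1$. Let $\cR^\perp$ be the orthogonal complement of $\cR$ in $W$. Put
$$K_\perp:=K_{\cR^\perp,L^{\alpha_0}},\qquad K_\cR:=K_{\cR,L^{1/2-\alpha}},\qquad\Psi':=\overline\Psi*K_\perp .$$
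The spectrum of $\overline\Psi-\Psi'$ lies in $\Sigma_*$, at distance at least $L^{\alpha_0}$ from $\cR$. So $S>L^{\alpha_0}$ there, by Lemma \ref{inverse}. The spectrum of $\Psi'*K_\cR-\overline\Psi*K$ lies in the region $\log^2L\le|t|\ll L^{1/2-\alpha}$, where $S\gg\log^4L$ by \eqref{Slow}. By Lemma \ref{smooth}(ii), both functions have expectation $O(L^{-2})$ at $X$. It remains to estimate $\Psi'-\Psi'*K_\cR$, which vanishes if $\Omega=\emptyset$.

Write $x=(y,x')\in\cR\oplus\cR^\perp$. We use the $y_\omega$ as coordinates on $\cR$; they are uniformly equivalent to orthonormal ones. Then $e^{A_Q}(y,x')=(e^Qy,B_Qx'+B_Q'y)$ for certain linear maps $B_Q,B_Q'$, where $(e^Qy)_\omega:=e^{Q(\omega)}y_\omega$. A change of variables gives
$$\Psi'(e^Qy,x')=\int\overline\Psi\big(e^{A_Q}(y,x'')\big)\,K_\perp(x'-B_Qx''-B'_Qy)\det B_Q\,dx''.$$
Differentiate in $Q$ at $Q=0$. The first factor has bounded derivatives, because they can be moved onto $\varpi$. After integration in $x''$, each derivative that falls on the other two factors costs at most $D^{O(1)}L^{\alpha_0}(1+|x|)$. The numbers $Q(\omega)$ are logarithmic coordinates near $y$. So, with $y_*:=\min_\omega|y_\omega|$,
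$$|\nabla_y^m\Psi'(x)|\ll_mC^d\Big(\frac{L^{2\alpha_0}(1+|x|)}{y_*}\Big)^m .$$

Put $\eta:=L^{-1/2+3\alpha}$, and suppose $y_*>\eta(1+|x|)$. Expand $\Psi'$ to a high fixed order $m$ on the ball of radius $L^{-1/2+2\alpha}$ about $y$. The remainder is $O(C^dL^{(2\alpha_0-\alpha)m})$. The kernel $K_\cR$ reproduces polynomials and is negligible outside this ball. Hence $(\Psi'-\Psi'*K_\cR)(x)=O(L^{-2})$. For all other $x$ we use the trivial bound $C^d$.

It remains to bound $\P(|y_\omega(X)|\le\eta(1+|X|))$. Split the indices into two halves, and write $X=X^1+X^2$ accordingly. On this event, $|y_\omega(X)|\le2\eta(1+|X^b|)$ for $b=1$ or $b=2$. We use Esseen's bound \cite{Es}: a sum of $n$ iid vectors in $\R^e$ that are not supported on a hyperplane lies in any given unit ball with probability $O(n^{-e/2})$. Here $e=1$ if $\K=\R$ and $\omega=\pm1$, and $e=2$ otherwise. Condition on the half $b$, and apply the bound to the other half, grouped into periods of $\omega^i$. Since $\eta\ge n^{-1/2}$, the probability is
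$$\ll\eta^e\sum_b\E(1+|X^b|)^e\ll D\eta^e .$$
As $C^dD\eta^e\ll\cE'$, the lemma follows.
\end{proof}

\subsection{Conclusion}

\begin{proposition}\label{approx}
We have $\E\prod_jN_{B_j}(f_\xi)=I(\xi)+O(L^{-1.01}+\cE)$.
\end{proposition}

\begin{proof}
Put $U_\lambda:=\{x:\m(Jx)\le\lambda L^{-1.1}\}$ and $V:=\{|x|>L^2\}$. For fixed $\lambda$, Lemma \ref{stab}(iii) gives
\begin{equation}\label{small}
\|1_{U_\lambda}+1_V\|_*\ll C^dL^{-1.1}.
\end{equation}
Also $\P(X\in V)\le DL^{-4}$.

Let $x\notin V$, let $Q$ lie in the support of $\varpi$, and let $|Jx''|\le L^{-1.15}$. Put $\tilde x:=e^{A_Q}x-x''$. Truncating $e^Q\cdot Jx$ causes an error $O((Cr)^d|x|)=O(L^{-8})$, so
$$\|J\tilde x-e^Q\cdot Jx\|\ll L^{-1.15}.$$
By Lemma \ref{stab}(i) and (ii), for a large constant $\lambda$ we have
$$x\notin U_1\Rightarrow\Theta(\tilde x)=\Theta(x),\qquad
x\in U_1\Rightarrow\tilde x\in U_\lambda,\qquad
x\notin U_{\lambda^2}\Rightarrow\tilde x\notin U_\lambda .$$
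Put $\Psi:=\Theta*K^+$ and $\Psi_1:=1_{U_\lambda}*K^+$. These implications and \eqref{fine} give
\begin{gather}
|\overline\Psi-\Theta|\ll d^k(1_{U_1}+1_V+L^{-10}),\label{sand}\\
1_{U_1}\le2\overline{\Psi_1}+1_V,\qquad0\le\overline{\Psi_1}\ll1_{U_{\lambda^2}}+1_V+L^{-10}.\nonumber
\end{gather}
Apply Lemma \ref{high} to $\Psi_1$, and then Lemma \ref{smooth}(i) and \eqref{small} to $\overline{\Psi_1}*K$. We obtain
$$\P(X\in U_1)\ll L^{-1.05}+\cE'=:\cE''.$$

Let $F=(F_j)$. Then $\E\|F-JX\|\ll(Cr)^d\le L^{-10}$. By Lemma \ref{stab}(i), $\Phi(F)=\Theta(X)$ outside an event of probability $O(\cE'')$. Lemma \ref{cluster}, H\"older's inequality and the bound $\Theta\le d^k$ give
$$\E\Phi(F)=\E\Theta(X)+O\big((\cE'')^{1-\alpha}\big).$$
Up to errors of the same size, we now replace $\E\Theta(X)$ by three quantities in turn: by $\E\overline\Psi(X)$, using \eqref{sand}; by $\E(\overline\Psi*K)(X)$, using Lemma \ref{high}; and by $I(\xi)$, using \eqref{sand}, \eqref{small} and Lemma \ref{smooth}(i). Finally $(\cE'')^{1-\alpha}\ll L^{-1.01}+\cE$, because $\eps=100\alpha$.
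\end{proof}

Apply Proposition \ref{approx} to $\xi$ and to $g$, and use \eqref{low} and $\delta(L)\gg1/L$. This proves the first assertions of Theorems \ref{main} and \ref{kac}. The assertions involving $\delta_*$ follow in the same way from \eqref{low*}, since $f_{\sigma_0g}$ and $f_g$ have the same zeroes. \qed

\section{The number of real zeroes}\label{real-sec}

We now prove Theorem \ref{real}. For real $x\neq0$, let $q_i$ be the probability distribution on $\{0,\dots,n\}$ proportional to $c_i^2x^{2i}$. Let $\sigma(x)$ be its standard deviation, and let $\tilde s_i$ be the index $i$ normalized to have mean zero and variance one. By the Kac--Rice formula, the real zeroes of $f_g$ have intensity $\sigma(x)/(\pi|x|)$ \cite{EK}.

\subsection{Proof of (i) and (ii)}

By Lemma \ref{cluster} we may discard the region $L(x)<1$. Cut the rest of $\R$ into intervals of length a small multiple of $\ell(x)$.

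In the Kac case, and in the flat case for $|x|>\sqrt n$, there are $O(1)$ intervals with $L\asymp2^l$ for each $l$. Summing geometric series gives
$$\sum_{l\ge0}\delta_*(2^l)=\E\sum_{l\geq0}\min(2^{l/2}|\xi|,2^{-l}\xi^4)\ll\E\xi^2=1 .$$
The terms $\cE$, with $\eps=1/20$, also have bounded sum. With the gaussian asymptotic, this proves (i).

In the remaining cases there are $O(2^l)$ intervals with $L\asymp2^l$, and $2^l\ll\sqrt n$. This proves (ii).

\subsection{Proof of (iii)}

Assume $\E\xi^4<\infty$. We refine Proposition \ref{replace}, keeping its notation and normalization. Let $\partial_i$ be the derivative in the direction $Pe_i$. Expanding to fourth order, the remainder is $O(C^d|v|^4\min(1,|v|))$. Therefore
$$\E\Psi(X_\xi)-\E\Psi(X_g)=\sum_i\Big(\frac{\kappa_3}6\E\partial_i^3\Psi(Y_i)+\frac{\kappa_4}{24}\E\partial_i^4\Psi(Y_i)\Big)+O\Big(\frac{C^d\vartheta_L}L\Big).$$
Here $\vartheta_L:=L^{-1/2}+\E\xi^4\min(1,|\xi|/\sqrt L)$ tends to zero. The hybrid $Y_i$ uses $\xi$ before the index $i$, zero at $i$, and $g$ after $i$.

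As in that proof, the expectation at a hybrid of a derivative of order at most six, in unit directions, is within $O(C^dL^{-1/2})$ of its value at $X_g$. We use this directly in the fourth order terms. In the third order terms we swap the coordinates $j<i$ and use parity, which gives
$$\E\partial_i^3\Psi(Y_i)=\frac{\kappa_3}6\sum_{j<i}\E\partial_j^3\partial_i^3\Psi(X_g)+O(C^d\beta_i^3/L).$$
Since $\sum_i\beta_i^3\le C^dL^{-1/2}$ and $\sum_i\beta_i^6\le C^dL^{-2}$, we arrive at
$$\E\Psi(X_\xi)-\E\Psi(X_g)=\E\cD\Psi(X_g)+O\Big(\frac{C^d\vartheta_L}L\Big),\qquad
\cD:=\frac{\kappa_4}{24}\sum_i\partial_i^4+\frac{\kappa_3^2}{72}\Big(\sum_i\partial_i^3\Big)^2 .$$

Let $k=1$, and let $B=B_1$ be a real interval. Sum over $d$ as in \eqref{low}, and use Proposition \ref{approx}. This gives
$$\E N_B(f_\xi)-\E N_B(f_g)=\cD_y\,\E(\Theta*K)(X_g+y)\big|_{y=0}+o(1/L).$$
The kernel $K$ can be removed at a cost $O(L^{-2})$. Indeed, the estimate in the proof of Lemma \ref{smooth} applies to the gaussian characteristic function on $|t|\ge\log^2L$.

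We compute $\E\Theta(X_g+y)$ by the Kac--Rice formula. At a point $x\in B$, orthonormalize the two linear forms given by the value and the derivative of the truncated series. Let $(y_1,y_2)$ be their values at $y$. Shifting by $y$ multiplies the intensity by
$$\Lambda(y_1,y_2):=e^{-y_1^2/2}\,\frac{\E|g+y_2|}{\E|g|}=e^{-y_1^2/2}\Big(1+\frac{y_2^2}2-\frac{y_2^4}{24}+\cdots\Big).$$
Truncation changes the two forms by $O(L^{-10})$ in operator norm. Up to this error, $\partial_i$ acts on $\Lambda$ as $(\operatorname{sgn}x)^i\sqrt{q_i}\,(\partial_{y_1}+\tilde s_i\partial_{y_2})$, apart from signs of $y_1$ and $y_2$ that do not matter.

Suppose that $L(x)\to\infty$, and in the flat case also that $\sqrt n-|x|\to\infty$. Then $q_i$ has an asymptotically gaussian profile with exponential tails. The weights $q_i^2$ have total mass $(1+o(1))/(2\sqrt\pi\sigma)$, and under them $\tilde s$ is asymptotically $N(0,\frac12)$. Hence
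\begin{equation}\label{four}
\sum_i\partial_i^4\Lambda(0)=\sum_iq_i^2(3-6\tilde s_i^2-\tilde s_i^4)=-\frac{3+o(1)}{8\sqrt\pi\,\sigma}.
\end{equation}
The weights $q_i^{3/2}$ have squared total mass $(\sqrt2+o(1))/(3\sqrt\pi\sigma)$, and under them $\tilde s$ is asymptotically $N(0,\frac23)$. Also
$$(\partial_{y_1}^3+2\partial_{y_1}\partial_{y_2}^2)^2\Lambda(0)=-15+12+4=1 .$$
For $x>0$ this evaluates the second term of $\cD$. For $x<0$ the alternating signs make that term $o(1/\sigma)$. Multiplying by $\sigma/(\pi|x|)$, we obtain
\begin{equation}\label{density}
\E N_B(f_\xi)-\E N_B(f_g)=\frac1{\pi^{3/2}}\int_B\Big(-\frac{\kappa_4}{64}+\frac{\sqrt2\,\kappa_3^2}{216}1_{x>0}\Big)\frac{dx}{|x|}+o(1/L).
\end{equation}

Sum over $n^{-1/2}\le|x|\le n^{1/2}$ in the elliptic case, and over $1\le|x|\le\sqrt n$ in the flat case. The totals are $(c_\xi+o(1))\log n$ and $(c_\xi/2+o(1))\log n$. Intervals on which \eqref{density} does not apply contribute $o(\log n)$, by Theorem \ref{main} and Lemma \ref{cluster}.

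It remains to evaluate the gaussian flat case, where $q_i$ is a truncated Poisson law. For $|x|\le\sqrt n$ we have $\sigma(x)=|x|(1+O(e^{-c(\sqrt n-|x|)}))$, and this range contributes $\frac2\pi\sqrt n+O(1)$. For $|x|=\sqrt n+u$ with $0\le u\le\sqrt n$ we have $\sigma(x)\ll\sqrt n/(1+u)$. When $u\to\infty$ and $u=o(\sqrt n)$, the law is asymptotically geometric and $\sigma(x)=(1+o(1))\sqrt n/(2u)$. So this range contributes $(\frac1{2\pi}+o(1))\log n$. \qed

\section{Optimality}\label{sharp-sec}

We prove Proposition \ref{sharp}. Let $\xi=\sqrt V g$, where $V$ is independent of $g$ and has mean one and variance $v$, with $\frac12\le V\le V_{\max}$. Take the reference point $z_1=\sqrt n/2$ in the flat case, $z_1=1$ in the elliptic case, and $z_1=1-n^{-1/2}$ in the Kac case. Let $B_1:=[z_1,z_1+\ell(z_1)/20]$.

Conditionally on the $V_i$ the polynomial is gaussian. By the Kac--Rice formula, its intensity at $x\in B_1$ is that of $f_g$ multiplied by
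$$\frac{\sqrt{A_0A_2-A_1^2}}{A_0},\qquad A_b:=\sum_iV_iq_i\tilde s_i^{\,b}.$$
Expand this factor to second order about $\E A=(1,0,1)$. Since $A_0\ge\frac12$, the remainder is $O(|A-\E A|^3)$. Rosenthal's inequality bounds its mean by $O((v/L)^{3/2}+vV_{\max}/L^2)$. So, for $L\ge V_{\max}$, the factor has mean
$$1+\frac v8\sum_iq_i^2(3-6\tilde s_i^2-\tilde s_i^4)+O\Big(\frac vL\sqrt{\frac{V_{\max}}L}\Big),$$
with absolute implied constants. Here $\kappa_4=3v$, so this agrees with the fourth order term in Section \ref{real-sec}.

The sum is given by \eqref{four} in the flat and elliptic cases. In the Kac case $q_i$ is asymptotically geometric, and the sum is $-(1+o(1))/(4\sigma)$. Hence, once $L$ exceeds a large absolute multiple of $V_{\max}$,
\begin{equation}\label{lower}
\E N_{B_1}(f_g)-\E N_{B_1}(f_\xi)\gg v/L .
\end{equation}
Any non-constant bounded $V$ now gives (ii).

For (i), let $V$ be proportional to $1+\sum_lM_l1_{E_l}$. Here the events $E_l$ are disjoint, $\P(E_l)=2^{-l}M_l^{-1-p/2}$, and the $M_l$ increase very rapidly. Then $\E|\xi|^{2+p}<\infty$. If the series is stopped at the $l$-th term, then $v\asymp2^{-l}M_l^{1-p/2}$. Choose the degree $n_l$ so that $L$ is comparable to a large absolute multiple of $M_l$. Then \eqref{lower} gives a discrepancy $\gg2^{-l}L^{-p/2}$, which exceeds $2\vartheta(L)L^{-p/2}$ if $M_l$ is large enough. The later terms change $\E N_{B_1}$ by at most $n_l(n_l+1)\sum_{l'>l}\P(E_{l'})$. This is negligible if the subsequent $M_{l'}$ are large enough.

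For (iii), $f_\xi(1)$ is a sum of an even number of random signs, so it vanishes with probability $\asymp n^{-1/2}$. The real and imaginary parts of $f_\xi(\ii)$ are two independent sums of this kind, so $f_\xi(\ii)=0$ with probability $\asymp n^{-1}$. For $f_g$ both events have probability zero. \qed

\begin{thebibliography}{99}

\bibitem{AN} A. Aguirre and H. H. Nguyen, \emph{Central limit theorem for real zeros of random Weyl polynomials with general coefficients}, arXiv:2609.06754.

\bibitem{ANW} A. Aguirre, H. H. Nguyen and J. Wang, \emph{Real roots of random Weyl polynomials with general coefficients: expectation and variance}, arXiv:2511.07735.

\bibitem{BCP} V. Bally, L. Caramellino and G. Poly, \emph{Non universality for the variance of the number of real roots of random trigonometric polynomials}, Probab. Theory Related Fields 174 (2019).

\bibitem{BD} P. Bleher and X. Di, \emph{Correlations between zeros of non-Gaussian random polynomials}, Int. Math. Res. Not. (2004).

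\bibitem{CN} N. Cook and H. H. Nguyen, \emph{Universality of the minimum modulus for random trigonometric polynomials}, Discrete Analysis (2021).

\bibitem{DNN} Y. Do, H. H. Nguyen and O. Nguyen, \emph{Random trigonometric polynomials: universality and non-universality of the variance for the number of real roots}, Ann. Inst. Henri Poincar\'e Probab. Stat. 58 (2022).

\bibitem{DNV} Y. Do, O. Nguyen and V. Vu, \emph{Roots of random polynomials with coefficients of polynomial growth}, Ann. Probab. 46 (2018).

\bibitem{EK} A. Edelman and E. Kostlan, \emph{How many zeros of a random polynomial are real?}, Bull. Amer. Math. Soc. 32 (1995).

\bibitem{Es} C. G. Esseen, \emph{On the concentration function of a sum of independent random variables}, Z. Wahrsch. Verw. Gebiete 9 (1968).

\bibitem{FK} H. Flasche and Z. Kabluchko, \emph{Real zeroes of random analytic functions associated with geometries of constant curvature}, J. Theoret. Probab. 33 (2020).

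\bibitem{IM} I. A. Ibragimov and N. B. Maslova, \emph{On the expected number of real zeros of random polynomials I}, Theory Probab. Appl. 16 (1971).

\bibitem{IKM} A. Iksanov, Z. Kabluchko and A. Marynych, \emph{Local universality for real roots of random trigonometric polynomials}, Electron. J. Probab. 21 (2016).

\bibitem{LN} P. Lam and O. Nguyen, \emph{On the first non-universal term in random polynomial real zeros}, arXiv:2509.12170.

\bibitem{LMS} A. Ledoan, M. Merkli and S. Starr, \emph{A universality property of Gaussian analytic functions}, J. Theoret. Probab. 25 (2012).

\bibitem{NNV} H. Nguyen, O. Nguyen and V. Vu, \emph{On the number of real roots of random polynomials}, Commun. Contemp. Math. 18 (2016).

\bibitem{NV} O. Nguyen and V. Vu, \emph{Roots of random functions: a framework for local universality}, Amer. J. Math. 144 (2022); arXiv:1711.03615.

\bibitem{Sh} T. Shirai, \emph{Limit theorems for random analytic functions and their zeros}, RIMS K\^oky\^uroku Bessatsu B34 (2012).

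\bibitem{TV} T. Tao and V. Vu, \emph{Local universality of zeroes of random polynomials}, Int. Math. Res. Not. (2015); arXiv:1307.4357.

\end{thebibliography}

\end{document}
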